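\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\nH}{\nabla_H}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\R}{\mathbb R}
\newcommand{\la}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}
\title[Weak solutions to the primitive equations]{Sharp well-posedness and nonuniqueness of weak solutions to the primitive equations without vertical diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Primitive equations, weak solutions, global well-posedness, nonuniqueness, without vertical diffusivity.}
\subjclass[2020]{35Q86, 35A02, 86A05, 86A10.}

\begin{abstract}
We study the three-dimensional primitive equations in a cylinder, with full viscosity and only horizontal diffusivity. We prove global well-posedness in the whole class of finite-energy weak solutions if the initial temperature is in $L^2$ and the initial velocity either is in $L^4$ or has $s>\frac12$ vertical derivatives in $L^2$. Li and Yuan required one vertical derivative of both. The exponents $4$ and $\frac12$ cannot be lowered: there are initial velocities in weak $L^4$, with $s$ vertical derivatives in $L^2$ for all $s<\frac12$, that generate a continuum of weak solutions satisfying the energy equality. These velocities are dense in the energy space, and no external force is used.
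\end{abstract}
\maketitle

\section{Introduction}
The primitive equations are the hydrostatic approximation of the Boussinesq system, and the basic model for the large-scale ocean and atmosphere. Lions, Temam and Wang \cite{LTW} constructed global weak solutions for all data of finite energy, and Cao and Titi \cite{CT} proved that strong solutions are global. Uniqueness of weak solutions has been obtained for special data: data with a vertical derivative in $L^2$, which give the $z$-weak solutions \cite{BGMR,Ju}, continuous data \cite{KPRZ}, and small bounded perturbations of regular data \cite{LT}. See also \cite{GGHHK} for well-posedness with bounded data and \cite{BI} for uniqueness criteria. The question for data in $L^p$ is stated as open in \cite{LT}. Recently Li, Liu, Titi and Wang \cite{LLTW} proved uniqueness for all $L^2$ data in two dimensions. In three dimensions, to our knowledge, nonuniqueness was known only for generalized solutions outside the energy class \cite{BMT}.

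Vertical mixing is much weaker than horizontal mixing, which motivates models with partial dissipation. With full viscosity and only horizontal diffusivity, global well-posedness was proved by Cao, Li and Titi \cite{CLT1} for periodic $H^2$ data, by Li and Yuan \cite{LY} in cylinders for $(v_0,T_0,\partial_zv_0,\partial_zT_0)\in L^2$, and by Wang and Ziane \cite{WZ} for $H^1$ data and a no-slip bottom. For the system with only horizontal viscosity, see \cite{CLT2,HSW}.

In this paper we determine how far the hypotheses of \cite{LY} can be weakened. Let $M\subset\R^2$ be a smooth bounded domain with points $x=(x_1,x_2)$. By a translation and a rescaling of $x,z,t$ and the unknowns, we may assume that both viscosities equal one, $0\in M$, and $\Omega=M\times(0,\pi)$. The system of \cite{LY} then reads
\begin{gather}
\partial_tv+\bv\cdot\nabla v-\Delta v+fv^\perp+\nH p_s=\nH\Pi,\qquad \nH\cdot\bar v=0,\label{v}\\
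\partial_tT+\bv\cdot\nabla T-\kappa\Delta_HT=0.\label{T}
\end{gather}
Here $v$ is the horizontal velocity, $v^\perp=(-v^2,v^1)$, $T$ is the temperature, $p_s=p_s(x,t)$ is the surface pressure, $f\in\R$, $\kappa>0$, and
\begin{gather*}
\bv=(v,w[v]),\qquad w[v]=-\int_0^z\nH\cdot v\,dz',\qquad \Pi=\int_0^zT\,dz',\\
\bar v=\frac1\pi\int_0^\pi v\,dz,\qquad\tilde v=v-\bar v.
\end{gather*}
With $\Gamma_s=\partial M\times(0,\pi)$ and $\alpha_T\ge0$, the boundary and initial conditions are
\begin{equation}\label{bc}
\begin{gathered}
v=0,\quad\partial_nT=-\alpha_TT\quad\text{on }\Gamma_s,\qquad\partial_zv=0\quad\text{at }z=0,\pi,\\
(v,T)|_{t=0}=(v_0,T_0).
\end{gathered}
\end{equation}
Let $\mathcal V=\{\varphi\in H^1(\Omega)^2:\varphi|_{\Gamma_s}=0,\ \nH\cdot\bar\varphi=0\}$, let $\mathcal H$ be its closure in $L^2$, and write $H^s_zL^2_H=H^s((0,\pi);L^2(M))$.

\begin{definition}
A \emph{weak solution} to \eqref{v}--\eqref{bc} is a weakly continuous map $(v,T):[0,\infty)\to\mathcal H\times L^2(\Omega)$, equal to $(v_0,T_0)$ at $t=0$, with $v\in L^2_{loc}([0,\infty);\mathcal V)$ and $\nH T\in L^2_{loc}([0,\infty);L^2)$, such that
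\begin{align*}
\frac d{dt}\int_\Omega v\cdot\varphi&=\int_\Omega v\cdot(\bv\cdot\nabla\varphi)-\nabla v:\nabla\varphi-fv^\perp\cdot\varphi-\Pi\,\nH\cdot\varphi,\\
\frac d{dt}\int_\Omega T\vartheta&=\int_\Omega(T\bv\cdot\nabla\vartheta-\kappa\nH T\cdot\nH\vartheta)-\kappa\alpha_T\int_{\Gamma_s}T\vartheta
\end{align*}
in $\mathcal D'(0,\infty)$, for all $\varphi\in\mathcal V\cap C^\infty(\overline\Omega)$ and $\vartheta\in C^\infty(\overline\Omega)$.
\end{definition}

Every weak solution satisfies the energy equalities (Proposition \ref{energy}), so this is the Leray--Hopf class. Our main results are the following.

\begin{theorem}\label{thm1}
Let $(v_0,T_0)\in\mathcal H\times L^2(\Omega)$, and assume that
\[
\text{\rm(A)}\quad\tilde v_0\in L^4(\Omega)\qquad\text{or}\qquad\text{\rm(B)}\quad v_0\in H^s_zL^2_H\text{ for some }s>\tfrac12 .
\]
Then \eqref{v}--\eqref{bc} has exactly one weak solution $(v,T)$. If $(v^n,T^n)$ are any weak solutions whose data tend to $(v_0,T_0)$ in $L^2$, then, for every $t>0$, $(v^n,T^n)\to(v,T)$ in $C([0,t];L^2)$ and $(\nabla v^n,\nH T^n)\to(\nabla v,\nH T)$ in $L^2(\Omega\times(0,t))$.
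\end{theorem}

\begin{theorem}\label{thm2}
Let $v^*\in\mathcal V\cap C^2(\overline\Omega)$ be a cosine polynomial in $z$, for instance $v^*=0$. There are $d_N\in\mathcal H$, $N\ge10$, smooth for $x\ne0$, with
\[
|d_N|\le C|x|^{-1/2},\qquad d_N\to0\text{ in }L^p\text{ and in }H^s_zL^2_H\quad\text{for all }p<4,\ s<\tfrac12,
\]
such that, for each $N$, the datum $(v^*+d_N,0)$ generates a continuum of distinct weak solutions, all with $T\equiv0$.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} contains the well-posedness statement of \cite{LY}, since $z$-weak solutions are weak solutions. It needs no derivative of $T_0$, it lowers the vertical regularity of $v_0$ from $1$ to any $s>\frac12$, or to none if $v_0\in L^4$, and it gives uniqueness among all weak solutions.
\end{remark}

\begin{remark}
Weak solutions are thus unique for all $v_0\in\mathcal H\cap L^p$ if and only if $p\ge4$, and uniqueness fails in $L^{4,\infty}$. On the scale $H^s_zL^2_H$ the threshold is $\frac12$; we do not decide the endpoint $s=\frac12$. Since $T\equiv0$ in Theorem \ref{thm2}, that theorem also holds with full diffusivity. Hence the uniqueness problem for three-dimensional weak solutions has a negative answer under the boundary conditions \eqref{bc}. We do not treat a no-slip bottom.
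\end{remark}

For Theorem \ref{thm1} we estimate the difference of two velocities in $H^{-1/2}$ in the vertical variable. This device is due to Iftimie \cite{If} for the anisotropic Navier--Stokes equations, and it is used in \cite{LLTW}, together with a symmetrization like the one in Lemma \ref{tri}. The $L^4$ bound is a truncated version of the estimate of $\tilde v$ in \cite{CT}, and the renormalization arguments follow \cite{DL,LL}. The temperatures are compared in a negative vertical norm that depends on time.

For Theorem \ref{thm2} we follow the principle of Jia and \v Sver\'ak \cite{JS} that instability of a self-similar flow leads to nonuniqueness; see also \cite{ABC}. Data built on a lacunary sequence of scales give nonuniqueness for the Navier--Stokes equations in \cite{CP} and, with Gaussian profiles and in the Leray--Hopf class, in \cite{HQSZ}. Our instability is specific to the hydrostatic system. A slowly varying vertical velocity shifts the phase of fast vertical oscillations. This changes their Reynolds stress, which in turn drives the vertical velocity. The operator describing this loop has a positivity property in Fourier variables, which yields a growing mode.

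The paper is arranged as follows. Section 2 contains the energy equalities and a compactness result. The a priori estimates are derived in Section 3, and Theorem \ref{thm1} is proved in Section 4. The unstable linear operator is studied in Section 5, and Theorem \ref{thm2} is proved in Section 6. We write $A\lesssim B$ for $A\le CB$, where $C$ may change from line to line.

\section{Preliminaries}
We extend $v$ and $\Pi$ to even $2\pi$-periodic functions of $z$. Then $w[v]$ is odd and \eqref{v} holds on $M\times\mathbb T$. Fourier coefficients in $z$ are denoted by $g_k$. Let $\Lambda$ be the multiplier $\la k=\max\{1,|k|\}$. Let $S_K$ be the multiplier $\eta(k/K)$, where $\eta\in C_c^\infty(-2,2)$ is even, $0\le\eta\le1$, and $\eta=1$ on $[-1,1]$. For a space $Z$ of functions of $z$ and a given time $t$, put
\begin{gather*}
|g|_{p,q}=\|g\|_{L^p(M;L^q_z)},\qquad\|g\|_{p,Z}=\|g\|_{L^p((0,t)\times M;Z)},\\
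\|g\|_E=\sup_{(0,t)}\|g\|_2+\|\nH g\|_{2,L^2}.
\end{gather*}
In Sections 2--4, $t$ stays in a bounded interval. The Ladyzhenskaya inequality, applied to $x\mapsto\|g(x,\cdot)\|_{L^2_z}$, gives
\begin{equation}\label{lad}
|g|_{4,2}^2\lesssim\|g\|_2(\|g\|_2+\|\nH g\|_2),\qquad\|g\|_{4,L^2}\lesssim\|g\|_E .
\end{equation}
The term $\|g\|_2$ in parentheses can be dropped if $g|_{\Gamma_s}=0$. We measure forces by
\[
\|F\|_{\mathcal F}=\inf\{\|F_1\|_{2,L^2}+\|F_2\|_{4/3,L^2}:F=\nH\cdot F_1+F_2\}.
\]

\begin{lemma}\label{chain}
Let $v\in L^\infty L^2\cap L^2\mathcal V$ and $\|F\|_{\mathcal F}<\infty$. Let $U\in L^2H^1(M\times\mathbb T)$ be weakly continuous in $L^2$ and vanish on $\partial M\times\mathbb T$.

(i) Suppose $\partial_tU+\bv\cdot\nabla U-\Delta U=F$. If $\Phi\in C^2$, $\Phi(0)=\Phi'(0)=0$ and $\Phi''$ is bounded, then
\[
\int\Phi(U(t))+\int_0^t\!\!\int\Phi''(U)(\nabla U,\nabla U)=\int\Phi(U(0))+\int_0^t\la{F,\Phi'(U)}.
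\]

(ii) Suppose $U\in L^2\mathcal V$ and $\partial_tU+\bv\cdot\nabla U-\Delta U+fU^\perp+\nH q=F$ with $q=q(x,t)$. Then the identity in (i) holds for $\Phi(U)=\frac12|U|^2$. In particular, $U$ is continuous in $L^2$ and $\|U\|_E\lesssim\|U(0)\|_2+\|F\|_{\mathcal F}$.
\end{lemma}

\begin{proof}
(i) Since $F_2$ and $\bv\cdot\nabla U$ are in $L^1$, Duhamel's formula gives $U\in C([0,t];L^1)$. First let $\Phi$ have compact support. Mollify the equation in time and test it with $\Phi'$ of the mollified function. Along a subsequence, this test function converges to $\Phi'(U)$ in $L^2H^1$ and boundedly a.e. The transport term becomes $\int\bv\cdot\nabla\Phi(U)=0$, and the identity follows. In general, apply it to $\Phi(\xi)\eta(|\xi|/R)$, whose second derivatives are bounded uniformly in $R$. Let $R\to\infty$, using dominated convergence and $|F_2||U|\in L^1$.

(ii) The mean $\bar U$ solves the two-dimensional Stokes system with force $\bar F-f\bar U^\perp-\nH\cdot\overline{v\otimes U}$. This force is in $L^2H^{-1}+L^{4/3}L^{4/3}$ and $\bar U\in L^4L^4$, so the classical energy identity holds for $\bar U$. Part (i) applies to $\tilde U$, because
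\begin{equation}\label{tilde}
\partial_t\tilde U+\bv\cdot\nabla\tilde U-\Delta\tilde U=\tilde F-f\tilde U^\perp-v\cdot\nH\bar U+\nH\cdot\overline{v\otimes U}.
\end{equation}
In the sum of the two identities, the terms containing $v$ add up to $\int(\bar v\cdot\nH\bar U)\cdot\bar U=0$.
\end{proof}

\begin{proposition}\label{energy}
Every weak solution belongs to $C([0,\infty);L^2)$ and satisfies
\begin{gather*}
\|v(t)\|_2^2+2\int_0^t\|\nabla v\|_2^2=\|v_0\|_2^2-2\int_0^t\!\!\int_\Omega\Pi\,\nH\cdot v,\\
\|T(t)\|_2^2+2\kappa\int_0^t\big(\|\nH T\|_2^2+\alpha_T\|T\|_{L^2(\Gamma_s)}^2\big)=\|T_0\|_2^2 .
\end{gather*}
\end{proposition}

\begin{proof}
For $v$, use Lemma \ref{chain}(ii). Extend $T$ evenly. Then $S_KT\in L^2H^1$ solves \eqref{T} with the right-hand side $[v\cdot\nH,S_K]T+[w\partial_z,S_K]T$. The first term tends to zero in $L^1$ because $v,\nH T\in L^2$. So does the second, by the commutator lemma \cite[Lemma II.1]{DL} in the variable $z$, because $\partial_zw,T\in L^2$. Test with $\Phi'(S_KT)$, where $\Phi(\xi)=\xi^2\eta(\xi/R)$, and let $K\to\infty$ and then $R\to\infty$. This gives the second equality. Weak continuity and continuity of the norm give strong continuity.
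\end{proof}

\begin{proposition}\label{compact}
Let $(v^n,T^n)$ be weak solutions whose data converge in $L^2$. Then a subsequence converges to a weak solution in the senses stated in Theorem \ref{thm1}.
\end{proposition}

\begin{proof}
By Proposition \ref{energy}, $v^n$ and $\Pi^n$ are bounded in $L^2H^1$. The time derivatives of $v^n$, $T^n$ and $\Pi^n$ are bounded in $L^2$ with values in the dual of the $H^3$ test functions. By the Aubin--Lions and Arzel\`a--Ascoli theorems, along a subsequence $v^n$ and $\Pi^n$ converge strongly in $L^2L^2$, and $(v^n,T^n)$ converges weakly in $L^2(\Omega)$, locally uniformly in time. All nonlinear terms pass to the limit, since
\[
\int_\Omega T^nw^n\partial_z\vartheta=-\int_\Omega\Pi^n\partial_z(w^n\partial_z\vartheta).
\]
So the limit is a weak solution. If $t_n\to t$, the right-hand sides of the energy equalities at $t_n$ converge to those of the limit at $t$. Each term on the left is weakly lower semicontinuous, so each term converges. This gives the strong convergences.
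\end{proof}

We use the following part of the theorem of Li and Yuan.

\begin{proposition}[{\cite[Theorem 1.1]{LY}}]\label{LY}
If $(v_0,T_0)\in\mathcal H\times L^2$ and $\partial_zv_0,\partial_zT_0\in L^2$, there is a weak solution which, on bounded time intervals, satisfies $\partial_zv\in L^\infty L^2\cap L^2H^1$, $\sqrt t(\partial_tv,\nabla^2v)\in L^2L^2$, and $\partial_zv=0$ at $z=0,\pi$.
\end{proposition}

Applying it to the data $S_n(v_0,T_0)$ and using Proposition \ref{compact}, we obtain a weak solution for every datum in $\mathcal H\times L^2$.

\section{A priori estimates}
For $R>0$ define $m\ge0$ and $\Phi$ by
\[
m(\xi)^2=\frac{|\xi|^2}{1+|\xi|^2/R^2},\qquad\Phi'(\xi)=m(\xi)^2\xi,\qquad\Phi(0)=0.
\]
Then $m^2I\le\Phi''\le3m^2I$ and $\frac14m^2|\xi|^2\le\Phi\le\frac12m^2|\xi|^2$. For $U$ as in Lemma \ref{chain}, put $m=m(U)$, $\varrho=m|U|$, $y=\int\Phi(U)$ and $D=\|m\nabla U\|_2^2$. Uniformly in $R$,
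\begin{equation}\label{trunc}
\|\varrho\|_2^2\lesssim y,\qquad\|\nabla\varrho\|_2^2\lesssim D,\qquad|\varrho|_{4,2}^2\lesssim y^{1/2}D^{1/2}.
\end{equation}

\begin{proposition}\label{L4}
Every weak solution with $\tilde v_0\in L^4$ satisfies
\[
\sup_{(0,t)}\|\tilde v\|_4+\big\||\tilde v||\nabla\tilde v|\big\|_{2,L^2}+\|\tilde v\|_{8,L^4}+\|v\|_{4,L^\infty}\le C,
\]
where $C$ depends on the data only through bounds for $\|\tilde v_0\|_4$ and $\|(v_0,T_0)\|_2$.
\end{proposition}

\begin{proof}
By \eqref{tilde}, Lemma \ref{chain}(i) applies to $U=\tilde v$ with
\[
F=\nH\tilde\Pi-f\tilde v^\perp-\tilde v\cdot\nH\bar v+\nH\cdot\overline{\tilde v\otimes\tilde v}.
\]
Since $m$ is an increasing function of $|\tilde v|$, Chebyshev's integral inequality gives $\|\tilde v\|_{L^2_z}\|m\|_{L^2_z}\lesssim\|\varrho\|_{L^2_z}$. Hence
\[
y'+D\lesssim\|\nH\bar v\|_2|\varrho|_{4,2}^2+|\tilde v|_{4,2}\big(|\varrho|_{4,2}+|T|_{4,2}\big)D^{1/2}.
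\]
By \eqref{trunc} and Young's inequality,
\[
y'+\tfrac12D\lesssim\big(\|\nH\bar v\|_2^2+|\tilde v|_{4,2}^4\big)y+|\tilde v|_{4,2}^2|T|_{4,2}^2 .
\]
The coefficients are integrable by \eqref{lad}. Gr\"onwall's inequality and $R\to\infty$ give the first two bounds. Thus $|\tilde v|^2$ is bounded in $L^\infty L^2\cap L^2H^1$, and so in the norms $\|\cdot\|_{4,L^2}$ and $\|\cdot\|_{2,L^\infty}$. Since $\bar v\in L^4L^4$, the other two bounds follow.
\end{proof}

In case (B) we assume from now on, as we may, that $s<1$.

\begin{proposition}\label{good}
Under (A) or (B) there are a weak solution and a time $t_1\in(0,1]$ such that, on $(0,t_1)$,
\begin{equation}\label{G}
\|v\|_{4,L^\infty}+\|t^{\gamma(1-1/q)}\partial_zv\|_{4,L^q}<\infty .
\end{equation}
In case (A), $q=4$ and $\gamma=\frac13$. In case (B), $q=2$, $\gamma\in(1-s,\frac12)$, and also $\|\Lambda^sv\|_E<\infty$.
\end{proposition}

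\begin{proof}
By Proposition \ref{compact} it suffices to prove uniform bounds for a convergent subsequence of the solutions given by Proposition \ref{LY} for the data $S_n(v_0,T_0)$. We omit the index $n$. Lemma \ref{chain}(i) applies to $\omega=\partial_zv$, which solves
\begin{equation}\label{om}
\partial_t\omega+\bv\cdot\nabla\omega-\Delta\omega=(\nH\cdot v)\omega-\omega\cdot\nH v-f\omega^\perp+\nH\partial_z\Pi,\qquad|\partial_z\Pi|=|T|.
\end{equation}

\emph{Case (A).} Proposition \ref{L4} bounds $\|v\|_{4,L^\infty}$. Take $U=\omega$ and move the horizontal derivatives off $v$ and $\Pi$:
\[
y'+D\lesssim\big(|v|_{4,\infty}|\varrho|_{4,2}+|T|_{4,2}|m|_{4,\infty}\big)D^{1/2}.
\]
Since $m^2\le\varrho$ and $\varrho=0$ at $z=0$, we have $|m|_{4,\infty}^4\lesssim\|\varrho\|_2\|\partial_z\varrho\|_2$. Therefore
\[
y'+\tfrac12D\lesssim(1+|v|_{4,\infty}^4)y+|T|_{4,2}^4 .
\]
Moreover,
\[
y\le\int m^2|\omega|^2=-\int\tilde v\cdot\partial_z(m^2\omega)\lesssim\big\||\tilde v||\omega|\big\|_2D^{1/2}.
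\]
Multiply the differential inequality by $t^2$ and use the last bound for the term $2ty$. Gr\"onwall's inequality and Proposition \ref{L4} bound $\int t^2D$, and hence $\int ty$. As $R\to\infty$ we get $\int_0^1t\|\omega\|_4^4\le C$, which is \eqref{G}.

\emph{Case (B).} Fix $r\in(\frac12,s)$ and test \eqref{v} with $\Lambda^{2s}v$. The nonlinear terms are sums over frequencies $j+k+l=0$. After symmetrization in $k$ and $l$, the vertical one has the coefficient
\[
k\la l^{2s}+l\la k^{2s}=k(\la l^{2s}-\la k^{2s})-j\la k^{2s}=O(|j|\la l^{2s})\qquad(|k|\le|l|).
\]
Since $|jw_j|\lesssim|\nH v_j|$, both terms are bounded by
\[
C\int_M\sum_{j+k+l=0}\max\{\la j,\la k,\la l\}^{2s}|\nH v_j||v_k||v_l| .
\]
The two largest frequencies are comparable, and $\sum|g_k|\lesssim\|g\|_{H^r}$. Put $\mathcal N(t)=\|\Lambda^sv\|_E+\|\Lambda^s\omega\|_{2,L^2}$ and $\epsilon(t)=\|\nH v\|_{2,L^2}+\|v\|_{4,L^2}$. Young's convolution inequality, \eqref{lad} and interpolation give
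\[
\mathcal N^2\le C+C\big(\|\nH v\|_{2,H^r}+\|v\|_{4,H^r}\big)\mathcal N^2\le C+C\epsilon^{1-r/s}\mathcal N^{2+r/s}.
\]
By the strong convergence in Proposition \ref{compact}, $\epsilon(t)\to0$ as $t\to0$, uniformly in $n$. As $\mathcal N$ is continuous, $\mathcal N(t_1)\le C$ for some $t_1$ independent of $n$. This also bounds $\|v\|_{4,L^\infty}$. Next, \eqref{om} gives
\[
\frac d{dt}\|\omega\|_2^2+\|\nabla\omega\|_2^2\lesssim|v|_{4,\infty}^4\|\omega\|_2^2+\|T\|_2^2 .
\]
Since $\|\omega\|_2\le\|\Lambda^sv\|_2^s\|\Lambda^s\omega\|_2^{1-s}$ and $\gamma>1-s$, H\"older's inequality bounds $\int_0^{t_1}t^{\gamma-1}\|\omega\|_2^2$. Multiplying by $t^\gamma$, we get $\|t^{\gamma/2}\omega\|_E\le C$, and \eqref{G} follows from \eqref{lad}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
Let $(v_1,T_1)$ be the solution of Proposition \ref{good}, and let $(v_2,T_2)$ be any weak solution with the same data. In this section the subscripts $1,2$ label the solutions. Put $u=v_2-v_1$, $\theta=T_2-T_1$ and $\bu=(u,w[u])$, and for $t\le t_1$ let
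\begin{gather*}
X(t)=\|\Lambda^{-1/2}u\|_E+\|u\|_{2,H^{1/2}},\qquad Y(t)=\|u\|_E,\\
Z(t)=\Big\|\sum_k\la k^{-1}|\nH u_k|\Big\|_{L^2((0,t)\times M)},\qquad\Theta(t)=\|\Pi_2-\Pi_1\|_{2,L^2}.
\end{gather*}
These functions are nondecreasing and tend to zero with $t$. Constants may depend on the two solutions but not on $t$, and $o(1)$ refers to $t\to0$. Interpolation gives, for $0<\epsilon<1$,
\begin{equation}\label{int}
\|w[u]\|_{2,L^\infty}\lesssim Z\lesssim X^{1-\epsilon}Y^\epsilon,\qquad\|u\|_{4,H^{-1/2}}+\|u\|_{8/3,L^2}\lesssim X .
\end{equation}
For the last norm we used $\|u\|_{L^2_z}^2\le\|u\|_{H^{-1/2}_z}\|u\|_{H^{1/2}_z}$. With $\phi=\Lambda^{-1}u$, define
\[
Q(a,c)=\int_0^t\!\!\int_\Omega c\cdot\big(a\cdot\nH\phi+w[a]\partial_z\phi\big).
\]

\begin{lemma}\label{tri}
We have $|Q(u,u)|\lesssim ZY^2$. If $a\in L^\infty L^2\cap L^2\mathcal V$ and $s>\frac12$, then
\[
|Q(a,u)|+|Q(u,a)|\lesssim\min\{\|a\|_{8,L^4},\|a\|_{4,H^s}\}X^2 .
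\]
\end{lemma}

\begin{proof}
The first bound follows from H\"older's inequality and \eqref{lad}. For the second, by \eqref{int} it suffices to bound each term by the integral over $(0,t)\times M$ of either
\begin{equation}\label{two}
\|\nH u\|_{H^{-1/2}_z}\|a\|_{L^4_z}\|u\|_{L^2_z}\qquad\text{or}\qquad\|\nH u\|_{H^{-1/2}_z}\|a\|_{H^s_z}\|u\|_{H^{-1/2}_z}.
\end{equation}
We have $\|\nH\phi\|_{H^{1/2}_z}+\|w[u]\|_{H^{1/2}_z}\lesssim\|\nH u\|_{H^{-1/2}_z}$, and $\partial_z\phi$ has Fourier coefficients $i\operatorname{sgn}(k)u_k$. Also $H^{1/2}\subset L^4$ and $H^s\cdot H^{1/2}\subset H^{1/2}$ on $\mathbb T$. This gives both bounds \eqref{two} for all terms except $\int w[a]\,u\cdot\partial_z\phi$.

After symmetrization, this term is a constant times
\[
\int_M\sum_{j+k+l=0,\ j\ne0}(\operatorname{sgn}k+\operatorname{sgn}l)\,\frac{\nH\cdot a_j}j\,u_k\cdot u_l .
\]
Only frequencies with $|k|+|l|=|j|$ contribute. Integrate by parts in $x$. For $r\in\{0,\frac12\}$, the Cauchy--Schwarz inequality in $(k,l)$ gives
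\[
\sum_{|k|+|l|=|j|}\frac{|a_j|}{|j|}|\nH u_k||u_l|\lesssim\|a\|_{H^r_z}\|\nH u\|_{H^{-1/2}_z}\|u\|_{H^{-r}_z},
\]
because $\sum_{|k|+|l|=|j|}\la k\la l^{2r}\lesssim|j|^{2+2r}$ for each $j\ne0$. This implies \eqref{two}.
\end{proof}

\begin{proposition}\label{XT}
For small $t$, $X(t)\lesssim\Theta(t)$.
\end{proposition}

\begin{proof}
Test the equation for $u$ with $S_K^2\phi$ and let $K\to\infty$. This is allowed because $\nH\phi$ and $w[v_i]$ have finite $\|\cdot\|_{2,L^\infty}$ norms, while $\partial_z\phi$ and $v_i$ have finite $\|\cdot\|_{4,L^2}$ norms. We obtain
\[
X^2\lesssim\sup_{(0,t)}|Q(v_2,u)+Q(u,v_1)|+\Theta X .
\]
In case (A), write $v_i=\bar v_i+\tilde v_i$. By Lemma \ref{tri} and Proposition \ref{L4}, the first term is at most $C\sum_i(\|\bar v_i\|_{4,L^2}+\|\tilde v_i\|_{8,L^4})X^2=o(1)X^2$, and the claim follows.

In case (B), write $Q(v_2,u)=Q(v_1,u)+Q(u,u)$. Since $\|v_1\|_{4,H^s}=o(1)$,
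\begin{equation}\label{XB}
X^2\lesssim ZY^2+\Theta^2 .
\end{equation}
For $K\ge1$, Lemma \ref{chain}(ii) applies to $U=v_2-S_Kv_1$, with transport velocity $\bv_2$ and
\[
F=-\bu\cdot\nabla S_Kv_1-[\bv_1\cdot\nabla,S_K]v_1+\nH(\Pi_2-S_K\Pi_1).
\]
The last term has $\mathcal F$-norm at most $C(\Theta+K^{-1})$. The symbol $d=\eta(k/K)-\eta((j+k)/K)$ vanishes unless $\max\{|j|,|k|\}\ge K/2$. It satisfies $|d|\le1$ and $|kd|\lesssim|j|$, as one sees by considering $|k|\le4K$ and $|k|>4K$. Hence
\[
\|[\bv_1\cdot\nabla,S_K]v_1\|_{4/3,L^2}\lesssim K^{-s}\|v_1\|_{4,H^s}\|\nH v_1\|_{2,H^s}\lesssim K^{-s}.
\]
Next, $u\cdot\nH a=\nH\cdot(u\otimes a)-(\nH\cdot u)a$ gives
\begin{equation}\label{hor}
\|u\cdot\nH a\|_{\mathcal F}\lesssim\|a\|_{4,L^\infty}Y=o(1)Y\qquad\text{for }a=v_1\text{ or }a=S_Kv_1,
\end{equation}
uniformly in $K$. Finally, $\|w[u]\partial_zS_Kv_1\|_{4/3,L^2}\lesssim K^{1-s}Z$ and $\|v_1-S_Kv_1\|_E\lesssim K^{-s}$. Altogether $Y\lesssim K^{-s}+K^{1-s}Z+\Theta$, and optimizing in $K$ gives $Y\lesssim Z^s+\Theta$.

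If $X\le\Theta$ there is nothing to prove. Otherwise, \eqref{int} and the boundedness of $Y$ give $Z\lesssim X^{1-\epsilon}$ and $Y\lesssim X^{s(1-\epsilon)}$. Choose $\epsilon$ with $(1+2s)(1-\epsilon)>2$. Then $ZY^2=o(1)X^2$, and \eqref{XB} gives the claim.
\end{proof}

\begin{proposition}\label{local}
The two solutions coincide on some interval $[0,t_0]$, $t_0>0$.
\end{proposition}

\begin{proof}
For small $t_0$ put $A=\sup_{t\le t_0}t^{-1/2}\Theta(t)$, which is finite since $\theta\in L^\infty L^2$. By Proposition \ref{XT}, $X\lesssim At^{1/2}$ for $t\le t_0$. Fix $\epsilon>0$ with $\delta:=\frac14-\frac\gamma2-\epsilon>0$. Constants below do not depend on $t_0$. A power weight in time will be estimated by splitting $(0,t)$ into dyadic intervals.

\emph{Step 1: the velocity.} By \eqref{int}, $B=\sup_{t\le t_0}t^{\epsilon-1/2}Z(t)$ is finite. By \eqref{G}, $\|t^{1/4}\partial_zv_1\|_{4,L^2}<\infty$, so
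\[
\|w[u]\partial_zv_1\|_{4/3,L^2}\lesssim\|t^{-1/4}w[u]\|_{2,L^\infty}\lesssim Bt^{1/4-\epsilon}.
\]
Lemma \ref{chain}(ii) for $u$, together with \eqref{hor}, gives $Y\lesssim(A+B)t^{1/4-\epsilon}$. Then \eqref{int}, with exponent $2\epsilon$, gives $B\lesssim A^{1-2\epsilon}(A+B)^{2\epsilon}$. Hence $B\lesssim A$, and
\begin{equation}\label{YZ}
Y\lesssim At^{1/4-\epsilon},\qquad Z\lesssim At^{1/2-\epsilon}.
\end{equation}

\emph{Step 2: the temperature.} Let $\sigma(t)=t^\gamma\le1$. Define $\psi$ by $\psi-\sigma^2\partial_z^2\psi=\theta$, with $\partial_z\psi=0$ at $z=0,\pi$, and put $H(t)=\|(\psi,\sigma\partial_z\psi)\|_E$. Note that $\int\theta\psi=\|(\psi,\sigma\partial_z\psi)\|_2^2$. Test
\[
\partial_t\theta+\nabla\cdot(\bv_1\theta)-\kappa\Delta_H\theta=-\nabla\cdot(\bu T_2)
\]
with $\psi$, one cosine mode at a time. The multiplier $(1+\sigma^2k^2)^{-1}$ is nonincreasing in time, the boundary term is nonnegative, and $\theta(t)\to0$ in $L^2$ as $t\to0$. Therefore
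\[
H^2\lesssim\int_0^t\Big|\int_\Omega\theta\,\bv_1\cdot\nabla\psi\Big|+\int_0^t\Big|\int_\Omega T_2\,\bu\cdot\nabla\psi\Big| .
\]
Since $\nabla\cdot\bv_1=0$, integration by parts gives
\[
\int_\Omega\theta\,\bv_1\cdot\nabla\psi=\sigma^2\int_\Omega\partial_z\psi\,\big(\partial_zv_1\cdot\nH\psi+2v_1\cdot\nH\partial_z\psi\big).
\]
By \eqref{lad} and the one-dimensional Gagliardo--Nirenberg inequality,
\[
\|\sigma\partial_z\psi\|_{4,L^2}+\|\sigma^{1/2-1/p}\nH\psi\|_{2,L^p}\lesssim H\qquad(2\le p\le\infty).
\]
Take $\frac1p=\frac12-\frac1q$. By \eqref{G}, the first integral is at most
\[
C\big(\|\sigma^{1-1/q}\partial_zv_1\|_{4,L^q}+\|v_1\|_{4,L^\infty}\big)H^2=o(1)H^2 .
\]
By \eqref{YZ}, the second is at most
\[
C\|T_2\|_{4,L^2}\big(\|\sigma^{-1/2}u\|_{4,L^2}+\|\sigma^{-1}w[u]\|_{2,L^\infty}\big)H\lesssim At^\delta H .
\]
Thus $H\lesssim At^\delta$. Since $\Pi_2-\Pi_1=\int_0^z\psi-\sigma^2\partial_z\psi$, we get $\Theta\lesssim At^{1/2+\delta}$, that is, $A\le Ct_0^\delta A$. For small $t_0$ this forces $A=0$. Then $\theta=0$ and $u=0$ on $[0,t_0]$.
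\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Existence was shown in Section 2. By Proposition \ref{local}, any two weak solutions with the given data coincide near $t=0$. In case (A), suppose that they coincide exactly up to a finite time $t_*$. They agree at $t_*$ by continuity, and $\tilde v(t_*)\in L^4$ by Proposition \ref{L4}. Proposition \ref{local}, applied from $t_*$, gives a contradiction. In case (B), the solutions agree up to some time at which $v\in H^1\subset L^4$, and case (A) applies from that time. Continuous dependence follows from uniqueness and Proposition \ref{compact}.
\end{proof}

\section{An unstable linear operator}
\subsection{Dyadic estimates}
For $j,n\in\mathbb Z$ put
\[
\tau_j=2^{-j},\qquad I_j=(\tau_j^2/4,\tau_j^2),\qquad\mu_n=2^n,\qquad\varepsilon_{n,j}=e^{-\mu_n^2\tau_j^2/4}.
\]
Let $D=\R^2$, or let $D=M$ and $j\ge0$. For functions of $(x,t)$, define
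\[
\|F\|_j=\|F\|_{L^2(D\times I_j)},\qquad[u]_{j,k}=\|(\partial_tu,\nH^2u,k^2u,u/t)\|_j .
\]
If $u=0$ on $\partial D$ and $\lambda=|k|+\tau_j^{-1}$, interpolation and the Ladyzhenskaya inequality give
\begin{equation}\label{emb}
\lambda^2\|u\|_j+\lambda\|\nH u\|_j+\lambda\sup_{I_j}\|u\|_{L^2(D)}+\|(\lambda u,\nH u)\|_{L^4(D\times I_j)}\lesssim[u]_{j,k}.
\end{equation}
Let $G_k$ be the solution operator of $\partial_t-\Delta_H+k^2$ on $\R^2$ with zero initial value, and let $G_k^M$ be its Dirichlet analogue on $M$. For both, and for the Stokes system on $M$ when $k=0$, the solution $u$ with force $F$ satisfies
\begin{equation}\label{mr}
[u]_{j,k}\lesssim\sum_{i\ge j}2^{j-i}\|F\|_i .
\end{equation}
Indeed, $\|u(t)\|_{L^2}\le\int_0^t\|F\|_{L^2}$ bounds $u/t$ on $I_j\cup I_{j+1}$. Maximal $L^2$ regularity, applied after a cutoff in time, bounds the other terms. Put $\|F\|_{(a)}=\sum_j2^{aj}\|F\|_j$ and $[u]_{(a)}=\sum_j2^{aj}[u]_{j,0}$. Then $[u]_{(a)}+k^2\|u\|_{(a)}\lesssim\|F\|_{(a)}$ for $a>-1$.

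Let
\[
g(x,t)=\frac{e^{-t}}{1+t}\,e^{-\frac{|x|^2}{4(1+t)}},\qquad g'=\partial_1g,\qquad(g_n,g_n')(x,t)=(g,g')(\mu_nx,\mu_n^2t).
\]
Let $h_n$ stand for either $g_n$ or $g_n'$. Then $(\partial_t-\Delta_H+\mu_n^2)h_n=0$, and
\begin{gather}
|\nH^ih_n|\lesssim\mu_n^i\varepsilon_{n,j}(1+\mu_n|x|)^{-2}\qquad(t\in I_j,\ i\le2),\label{gau}\\
\sum_n\mu_n^\sigma\varepsilon_{n,j}\lesssim\tau_j^{-\sigma}\qquad(\sigma>0).\label{sum}
\end{gather}
By \eqref{emb} it follows that
\[
\sum_n\mu_n^{3/2}\|h_n\nH u\|_j\lesssim\tau_j^{-1/2}[u]_{j,0},\qquad\sum_m\mu_m^{1/2}\|\nH(h_mu)\|_j\lesssim\tau_j^{1/2}[u]_{j,0}.
\]
Use \eqref{mr} with the weights $a$ and $a-\frac12$. For $a\ge0$ and arbitrary $k,k_n$ we obtain
\begin{equation}\label{loop}
\sum_{m,n}\mu_m^{1/2}\mu_n^{3/2}\big\|\nH\big(h_mG_{k_n}(h_n\nH G_kF)\big)\big\|_{(a)}\lesssim\|F\|_{(a)}.
\end{equation}
The same proof works on $M$, and for any $h_n$ satisfying \eqref{gau}. We will also use the following refinement.

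\begin{remark}\label{small}
Let $\delta_n$ be bounded, with $\delta_n\to0$ as $n\to+\infty$. With a factor $\delta_n$ inserted, the sum \eqref{sum} is $o(\tau_j^{-\sigma})$ as $j\to\infty$. Hence, if a factor $\delta_m$ or $\delta_n$ is inserted in \eqref{loop} and time is restricted to $(0,\tau_J^2)$, the constant tends to zero as $J\to\infty$.
\end{remark}

\subsection{The horizontal operator}
For vector fields $F$ on $\R^2\times(0,\infty)$, define
\begin{gather*}
\mathcal Q^nW=\mu_n^2\big(g_nG_{\mu_n}(g_n'W)-g_n'G_{\mu_n}(g_nW)\big),\\
\mathcal K^nF=-e_1\,\partial_1\mathcal Q^n(\nH\cdot G_0F),\qquad\mathcal K=\sum_{n\in\mathbb Z}\mathcal K^n .
\end{gather*}
By \eqref{loop}, $\mathcal K$ is bounded for $\|\cdot\|_{(a)}$ when $a\ge0$. It is causal, and it commutes with the dilation $F\mapsto F(2x,4t)$, which shifts $n$ by one. Identify $F$ with the sequence
\[
F^{(j)}(x,t)=4^{-j}F(2^{-j}x,4^{-j}t)\in\mathcal E:=L^2(\R^2\times I_0;\mathbb C^2),\qquad\|F^{(j)}\|_{\mathcal E}=\|F\|_j .
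\]
Then $(\mathcal KF)^{(j)}=\sum_{l\ge0}K_lF^{(j+l)}$, with uniformly bounded operators $K_l$ on $\mathcal E$. The symbol $K(\zeta)=\sum_{l\ge0}\zeta^lK_l$ is analytic for $|\zeta|<1$.

Each $K_l$ is compact. Indeed, the sum over $n$ that defines it converges in norm. In each term, $G_{\mu_n}$ maps into $L^2H^2\cap H^1L^2$, and one then multiplies by a Gaussian and takes only one derivative.

\begin{lemma}\label{eig}
The operator $K(\frac12)$ has a nonzero purely imaginary eigenvalue.
\end{lemma}

\begin{proof}
Let $\mathsf h(x,t)$ be the heat kernel of $\R^2$. For $s<t$ put $\beta=\frac{1+s}{1+t}$ and $\sigma=\beta(t-s)$. Completing the square gives
\[
e^{-(t-s)}\mathsf h(x-y,t-s)g(y,s)=g(x,t)\,\mathsf h(y-\beta x,\sigma).
\]
Since $g'=-\frac{x_1}{2(1+t)}g$, we find
\begin{align*}
\mathcal Q^0W(x,t)&=-g(x,t)^2\int_0^t\!\!\int\frac{y_1-\beta x_1}{2(1+s)}\,\mathsf h(y-\beta x,\sigma)W(y,s)\,dy\,ds\\
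&=-g(x,t)^2\int_0^t\frac{t-s}{1+t}\,\big(e^{\sigma\Delta_H}\partial_1W(s)\big)(\beta x)\,ds .
\end{align*}
Restrict to fields parallel to $e_1$ and treat them as scalars. Then
\begin{equation}\label{K0}
\mathcal K^0F=\partial_1\Big[g^2\int_0^t\frac{t-s}{1+t}\,\big(e^{\sigma\Delta_H}\partial_1^2G_0F(s)\big)(\beta x)\,ds\Big].
\end{equation}

Let $\mathcal C_+$ (respectively $\mathcal C_-$) be the cone of functions whose Fourier transform in $x$ is real, even (respectively odd) in $\xi_1$, and nonnegative for $\xi_1>0$. Both cones are preserved by $-\partial_1^2$, the heat flow, dilations, and time integrals with positive weights. Multiplication by $g^2$ is convolution of the transform with a centered Gaussian $\mathsf g$. It also preserves both cones, because
\begin{equation}\label{refl}
\mathsf g(\xi_1-\xi_1',\xi_2-\xi_2')>\mathsf g(\xi_1+\xi_1',\xi_2-\xi_2')\qquad(\xi_1,\xi_1'>0).
\end{equation}
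Finally, $-i\partial_1$ exchanges the cones. By \eqref{K0} and dilation, each $i\mathcal K^n$ maps $\mathcal C_\pm$ into $\mathcal C_\mp$. Hence so does $iK(\frac12)$, and $B=-K(\frac12)^2$ preserves $\mathcal C_+$.

Let $K_1^0$ be the contribution of $\mathcal K^0$ to $K_1$. Its input is supported in $t<\frac14$. By \eqref{K0} and \eqref{refl}, it follows that for each nonzero $e\in\mathcal C_\pm$ the transform of $iK_1^0e$ is continuous and strictly positive on $\{\xi_1>0\}\times\overline{I_0}$. Take $e$ independent of time, with $\hat e$ the indicator function of $\{1\le|\xi_1|\le2,\ |\xi_2|\le1\}$. In the order defined by $\mathcal C_+$,
\[
Be\ge\tfrac14(iK_1^0)^2e\ge ce\qquad\text{for some }c>0.
\]
Thus $\|B^ne\|\ge c^n\|e\|$, and $B$ has positive spectral radius on the real Hilbert space $\mathcal C_+-\mathcal C_+$. By the Krein--Rutman theorem \cite{KR}, if a compact operator preserves a closed generating cone and has positive spectral radius, then this radius is an eigenvalue. So $K(\frac12)^2$ has a negative eigenvalue, and the lemma follows.
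\end{proof}

\subsection{Coupling with the vertical variable}
On series $p=\sum_{k\ge1}p_k\cos kz$ with the norm $\sum k^{-3/4}|p_k|$, let $\mathcal Tp$ be $\sin z\int_0^zp$ minus its mean. Thus
\[
\mathcal T\cos kz=\frac{\cos(k-1)z-\cos(k+1)z}{2k},
\]
with the constant term omitted when $k=1$. If $P$ is the projection onto the modes $1\le|k|\le L$, then $\|\mathcal T-P\mathcal TP\|\lesssim L^{-1}$.

Let $j_0$ be the first positive zero of the Bessel function $\mathsf J_0$. The recurrence $\mathsf J_{k-1}+\mathsf J_{k+1}=\frac{2k}x\mathsf J_k$ shows that $p_k=k\,i^k\mathsf J_k(j_0)$ defines an eigenvector of $\mathcal T$ with eigenvalue $i/j_0$. By conjugation, $-i/j_0$ is an eigenvalue too. Hence, by Lemma \ref{eig}, we can fix $\alpha>0$ such that
\begin{equation}\label{alpha}
\alpha\,\mathcal T\otimes K(\tfrac12)\text{ has the eigenvalue }1 .
\end{equation}

Let $\mathbb W_J$ be the space of real fields $F=\sum_{k\ge1}F_k(x,t)\cos kz$ on $\R^2\times\mathbb T\times(0,\tau_J^2)$, with the norm $\sum_kk^{-3/4}\|F_k\|_{(a)}$. We say that a bounded operator has \emph{property $(\mathrm P_C)$} if it has a nontrivial kernel and a right inverse of norm at most $C$.

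\begin{proposition}\label{model}
There are $a\in(0,\frac14)$ and $C_*$ such that $I-\alpha\mathcal T\otimes\mathcal K$ has property $(\mathrm P_{C_*})$ on $\mathbb W_J$ for every $J$.
\end{proposition}

\begin{proof}
The operators $\mathcal T\otimes K(\zeta)$ are compact on the space of $\mathcal E$-valued cosine series, being norm limits of $P\mathcal TP\otimes K(\zeta)$. If $F\in\mathcal E$ vanishes for $t<t'$, the energy estimate for the heat equation gives
\[
\|K_0F\|_{L^2(\R^2\times(t',t'+\delta))}\le C\delta\|F\|_{L^2(\R^2\times(t',t'+\delta))}.
\]
Stepping forward in time, we see that $I-\alpha\mathcal T\otimes K(0)$ is injective, hence invertible. By the analytic Fredholm theorem, $I-\alpha\mathcal T\otimes K(\zeta)$ is invertible outside a discrete subset of the unit disc.

Choose $a\in(0,\frac14)$ such that the circle $|\zeta|=2^{-a}$ avoids this subset. Near the circle, the inverse has a Laurent series $\sum_{l\in\mathbb Z}\zeta^lR_l$ with $C_*:=\sum2^{-al}\|R_l\|<\infty$. Then $(RF)^{(j)}=\sum_lR_lF^{(j+l)}$ defines an inverse of $I-\alpha\mathcal T\otimes\mathcal K$ on the whole time axis, of norm at most $C_*$. For $F\in\mathbb W_J$, extend $F$ by zero, apply $R$, and restrict to $t<\tau_J^2$. By causality, this is a right inverse on $\mathbb W_J$.

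If $e$ is the eigenvector in \eqref{alpha}, then $F^{(j)}=2^{-j}e$, $j\ge J$, lies in the kernel and has finite norm, since $a<1$. As $\mathcal T$ and $\mathcal K$ are real operators, we may pass to real or imaginary parts.
\end{proof}

\begin{lemma}\label{stab}
(i) If $B$ has $(\mathrm P_C)$ and $\|B'-B\|\le\frac1{2C}$, then $B'$ has $(\mathrm P_{2C})$.

(ii) If $I-B$ has $(\mathrm P_C)$ and the range of $B$ lies in a closed subspace, then the restriction of $I-B$ to that subspace has $(\mathrm P_C)$.
\end{lemma}

\begin{proof}
Let $R$ be the right inverse. In (i), $B'R$ is invertible and $R(B'R)^{-1}$ is a right inverse of $B'$. If $B'$ were injective, then $R$, and hence $B$, would be invertible, which is false. In (ii), the kernel lies in the subspace, and $R=I+BR$ preserves the subspace.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
\subsection{The approximate solution}
For $n\ge10$ put $\nu_n=2^{\lfloor n/2\rfloor}$ and
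\begin{align*}
p_n&=\cos\mu_nz,&q_n&=\sin z\sin\mu_nz+\cos z\cos(\mu_n+\nu_n)z,\\
p_n^*&=-\sin\mu_nz,&q_n^*&=\sin z\cos\mu_nz-\cos z\sin(\mu_n+\nu_n)z .
\end{align*}
Each of these has at most eight nonzero Fourier coefficients, at frequencies $|k|=\mu_n+O(\nu_n)$. We have $\partial_zp_n=\mu_np_n^*$ and $\partial_zq_n=\mu_nq_n^*+O(\nu_n)$, coefficient by coefficient.

Consider a product of two of these functions, with indices $m\le n$. All its frequencies satisfy $|k|\ge\frac14\mu_n^{1/2}$, except, when $m=n$, for a part with $|k|\le2$. Denoting this part by braces, we compute
\begin{equation}\label{low}
\begin{gathered}
\{p_n^2\}=\{q_n^2\}=\tfrac12,\qquad\{p_nq_n\}=\{p_np_n^*\}=\{q_nq_n^*\}=0,\\
\{p_nq_n^*\}=-\{q_np_n^*\}=\tfrac12\sin z .
\end{gathered}
\end{equation}

Fix $N\ge10$, and fix $\chi\in C_c^\infty(M)$ equal to one near $0$. Define
\[
b_0=v^*,\qquad b_n=\sqrt{\alpha\mu_n}\,\chi\,(g_np_n+g_n'q_n)\,e_1,\qquad b=b_0+\sum_{n\ge N}b_n,
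\]
and $d_N=\sum_{n\ge N}b_n|_{t=0}$. We have $|b_n(0)|\lesssim\mu_n^{1/2}(1+\mu_n|x|)^{-2}$, so $|d_N|\lesssim|x|^{-1/2}$. Moreover,
\[
\|b_n(0)\|_p\lesssim\mu_n^{1/2-2/p},\qquad\|\Lambda^sb_n(0)\|_2\lesssim\mu_n^{s-1/2},\qquad\bar b_n=0\qquad(n\ge N).
\]
Thus $d_N$ has the properties stated in Theorem \ref{thm2}; smoothness for $x\ne0$ follows from the Gaussian decay. Likewise, $b\in C([0,1];\mathcal H)\cap L^2(0,1;\mathcal V)$.

From now on $n$ ranges over $\{0\}\cup\{N,N+1,\dots\}$, and constants may depend on $v^*$. Each $b_n$ has a bounded number of frequencies, all $O(\mu_n)$. By \eqref{gau}, for $t\in I_j$ and $j\ge0$, the Fourier coefficients satisfy
\begin{equation}\label{bn}
\begin{gathered}
|(b_n)_k|+\mu_n^{-1}|\nH(b_n)_k|+|w[b_n]_k|+\mu_n^{-3/2}|((\partial_t-\Delta)b_n)_k|\\
\lesssim\mu_n^{1/2}\varepsilon_{n,j}(1+\mu_n|x|)^{-2}.
\end{gathered}
\end{equation}

Let $a$ be as in Proposition \ref{model}. For real even fields on $M\times\mathbb T\times(0,\tau_J^2)$, $J\ge0$, define
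\begin{gather*}
\rho_{j,k}=|k|^{-3/4}\mathbf 1_{k\ne0}+\tau_j^{1/2},\\
\|F\|_{\mathbb Y}=\sum_{j\ge J}\sum_k2^{aj}\rho_{j,k}\|F_k\|_j,\qquad\|u\|_{\mathbb X}=\sum_{j\ge J}\sum_k2^{aj}\rho_{j,k}[u_k]_{j,k}.
\end{gather*}
Elements of $\mathbb X$ are required to take values in $\mathcal V$. Let $\mathcal S$ be the solution operator of $\partial_tu-\Delta u+\nH q=F$, $\nH\cdot\bar u=0$, with $u(0)=0$ and $u|_{\Gamma_s}=0$. It acts as $G_k^M$ on the modes $k\ne0$, and as the Stokes solution operator on the mean. By \eqref{mr}, $\mathcal S:\mathbb Y\to\mathbb X$ is bounded uniformly in $J$. Put
\begin{gather*}
\mathcal B(u,u')=\nH\cdot(u\otimes u')+\partial_z(w[u]u'),\qquad\mathcal Lu=\mathcal B(b,u)+\mathcal B(u,b)+fu^\perp,\\
\mathcal R=(\partial_t-\Delta)b+\mathcal B(b,b)+fb^\perp .
\end{gather*}
Then $v=b+\mathcal SF$ solves \eqref{v} with $T=0$ provided that
\begin{equation}\label{fix}
(I+\mathcal L\mathcal S)F=-\mathcal R-\mathcal B(\mathcal SF,\mathcal SF).
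\end{equation}

All the norms are weighted $\ell^1$ sums, so it suffices to prove operator bounds for one interval $I_j$ and one input mode. In doing so we write $\tau$, $\rho_k$, $\varepsilon_n$ for $\tau_j$, $\rho_{j,k}$, $\varepsilon_{n,j}$. Note that $\tau^{1/2}\le\rho_k\le2$, and that $|k|\rho_k$ is increasing in $|k|$ and subadditive.

\begin{lemma}\label{res}
We have $\|\mathcal R\|_{\mathbb Y}\lesssim2^{-J/8}$ and $\|\mathcal B(u,u')\|_{\mathbb Y}\lesssim2^{-aJ}\|u\|_{\mathbb X}\|u'\|_{\mathbb X}$.
\end{lemma}

\begin{proof}
We use \eqref{bn} and $\|(1+\mu_n|x|)^{-2}\|_j\lesssim\tau/\mu_n$. The linear terms of $\mathcal R$ coming from $b_n$ contribute at most $C\mu_n\tau\varepsilon_n\rho_{\mu_n}$ to $\sum_l\rho_l\|\mathcal R_l\|_j$.

Let $m\le n$. Each mode $l$ of the horizontal terms of $\mathcal B(b_m,b_n)$ and $\mathcal B(b_n,b_m)$ has norm at most $C\mu_m^{1/2}\mu_n^{1/2}\tau\varepsilon_n$. By the first line of \eqref{low}, either $l=0$ or $|l|\gtrsim\mu_n^{1/2}$, so $\rho_l\lesssim\mu_n^{-3/8}+\tau^{1/2}$. For the vertical terms the bound has the extra factor $|l|/\mu_n$, and $|l|\rho_l\lesssim\mu_n\rho_{\mu_n}$. Summing over $m$ and using \eqref{sum}, we get
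\[
\sum_l\rho_l\|\mathcal R_l\|_j\lesssim\sum_n\mu_n\tau\varepsilon_n(\mu_n^{-3/8}+\tau^{1/2})\lesssim\tau^{3/8}.
\]
Since $a<\frac14$, the first claim follows.

Now let $u,u'$ be single modes $k,k'$ with $[u_k]_{j,k}=[u'_{k'}]_{j,k'}=1$, and let $l=k+k'$. By the $L^4$ bounds in \eqref{emb}, the horizontal term has norm at most $C\tau\le C\rho_k\rho_{k'}$. The vertical term vanishes if $k=0$. Otherwise its norm, multiplied by $\rho_l$, is at most
\[
C\,\frac{|k|\rho_k+|k'|\rho_{k'}}{|k|\,(|k'|+\tau^{-1})}\lesssim\tau\rho_k+\frac{\rho_{k'}}{|k|}\lesssim\rho_k\rho_{k'} .
\]
The weights $2^{aj}$ give the factor $2^{-aJ}$.
\end{proof}

\subsection{The linearized operator}
Recall that $P$ projects onto the modes $1\le|k|\le L$, and let $P'=I-P$. Put
\[
Hu=\nH\cdot(b\otimes u+u\otimes b),\qquad Vu=\partial_z(w[u]b).
\]
In this subsection, $o(1)$ denotes a number or an operator that tends to zero, in norm, as $J\to\infty$ with $L$ fixed. The constants in $\lesssim$ and $O(\cdot)$ are independent of $L$ and $J$.

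\begin{lemma}\label{lin}
As operators from $\mathbb X$ to $\mathbb Y$,
\begin{gather*}
\|H\|+\|V\|\lesssim1,\qquad\|P'H\|+\|VP'\|\lesssim L^{-1/4}+o(1),\\
\|HP\|+\|PV\|+\|\mathcal L-H-V\|+\|VP-w[P\,\cdot\,]\,\partial_zb\|=o(1).
\end{gather*}
\end{lemma}

\begin{proof}
Let $u$ be a single mode $k$ with $[u_k]_{j,k}=1$. The output norms are to be compared with $\rho_k$. By \eqref{sum},
\[
\sum_n\mu_n^{1/2}\varepsilon_n\lesssim\tau^{-1/2},\qquad\sum_n\mu_n^{3/2}\rho_{\mu_n}\varepsilon_n\lesssim\tau^{-1}.
\]
From \eqref{emb} and \eqref{bn} we get $\sum_l\|(Hu)_l\|_j\lesssim\tau^{1/2}\le\rho_k$. The three bounds on $H$ follow, because $\rho_l\le L^{-3/4}+\tau^{1/2}$ on the range of $P'$ and $\rho_k\ge L^{-3/4}$ on the range of $P$.

If $k=0$, then $Vu=0$. Otherwise $\|w[u]_k\|_j\lesssim\tau/|k|$, and so
\[
\sum_l\rho_l\|(Vu)_l\|_j\lesssim\frac\tau{|k|}\sum_n\mu_n^{1/2}\varepsilon_n\big(|k|\rho_k+\mu_n\rho_{\mu_n}\big)\lesssim(\tau^{1/2}+|k|^{-1/4})\rho_k .
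\]
This bounds $V$ and $VP'$. The part of this sum with $|l|\le L$ is at most $CL\tau^{1/2}/|k|$, which bounds $PV$. The term $(\partial_zw[u])b$ contributes at most $C\tau^{1/2}$, which is $o(1)\rho_k$ on the range of $P$.

Finally, $\mathcal Lu-Hu-Vu=\partial_z(w[b]u)+fu^\perp$. With $\lambda=|k|+\tau^{-1}$, this contributes at most
\[
C\lambda^{-2}\big(\tau^{-1/2}|k|\rho_k+\tau^{-1}+\rho_k\big)\lesssim\tau^{1/2}\rho_k .\qedhere
\]
\end{proof}

Put $A_1=P'V\mathcal SP$ and $A_2=PH\mathcal SP'$. These operators are uniformly bounded on $\mathbb Y$, and $A_1^2=A_2^2=0$. By Lemma \ref{lin} and direct multiplication,
\begin{equation}\label{schur}
\begin{gathered}
\mathcal L\mathcal S=A_1+A_2+O(L^{-1/4})+o(1),\\
I+A_1+A_2=(I+A_2)(I-A_2A_1)(I+A_1).
\end{gathered}
\end{equation}
Extension by zero identifies $P\mathbb Y$ with a closed subspace of $\mathbb W_J$. The two norms agree within a factor $2$ once $\tau_J^{1/2}\le L^{-3/4}$. Let $\mathbf 1_M$ denote restriction to $M$.

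\begin{lemma}\label{ident}
On $\mathbb W_J$ we have $A_2A_1\mathbf 1_MP=\alpha P\mathcal TP\otimes\mathcal K+o(1)$.
\end{lemma}

\begin{proof}
Let $F=PF$. By Lemma \ref{lin}, up to an $o(1)$ operator, $A_2A_1\mathbf 1_MF$ equals
\begin{equation}\label{mn}
\sum_{m,n}P\,\nH\cdot(b_m\otimes u^n+u^n\otimes b_m),\qquad u^n=\mathcal S\big(w[\mathcal S\mathbf 1_MF]\,\partial_zb_n\big).
\end{equation}
For fixed $L$, each term is a bounded number of expressions of the type estimated in \eqref{loop}. We make four changes. By \eqref{loop} and Remark \ref{small}, each of them costs $o(1)$.

(1) Discard the terms with $\min\{m,n\}\le n_1$, where $n_1\ge N$ is large in terms of $L$. The remaining $u^n$ have zero mean and are parallel to $e_1$. By the separation of frequencies, $P$ annihilates the remaining terms with $m\ne n$.

(2) Replace $\partial_zq_n$ by $\mu_nq_n^*$. The relative error is $O(\nu_n/\mu_n)$.

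(3) The outer $\mathcal S$ in $u^n$ acts on modes with $|l|=\mu_n+O(\nu_n+L)$. Replace it by $G^M_{\mu_n}$. Since $G^M_l-G^M_{\mu_n}=(\mu_n^2-l^2)G_l^MG^M_{\mu_n}$, the relative error is $O((\nu_n+L)/\mu_n)$. In the same way, replace the inner $\mathcal S$ by $G_0^M$, with relative error $O(L^2\tau_J^2)$.

(4) Replace each $G^M_k\mathbf 1_M$ by $G_k$. To justify this, note that each occurrence is multiplied by $\chi$. Take $\chi'\in C_c^\infty(M)$ equal to one near $\operatorname{supp}\chi$. For a force $F'$, the difference $y=G_k^M\mathbf 1_MF'-G_kF'$ satisfies
\[
\chi'y=-G_k(2\nH\chi'\cdot\nH y+y\Delta_H\chi').
\]
By \eqref{emb} and \eqref{mr}, the relative error is $O(\tau_J)$. Then remove $\chi$. By \eqref{gau}, the relative error is $O(\mu_n^{-2})$.

Put $W=-\int_0^z\nH\cdot G_0F$. After these changes, \eqref{mn} has become
\[
2\alpha\,Pe_1\partial_1\sum_{n>n_1}\mu_n^2\,(g_np_n+g_n'q_n)\big(G_{\mu_n}(g_nW)\,p_n^*+G_{\mu_n}(g_n'W)\,q_n^*\big).
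\]
Since $W$ has frequencies at most $L$, only the parts \eqref{low} of the products survive the projection $P$. The result is $\alpha Pe_1\partial_1\sum_{n>n_1}\sin z\,\mathcal Q^nW$, which equals $\alpha(P\mathcal T\otimes\sum_{n>n_1}\mathcal K^n)F$. Adding the terms with $n\le n_1$, $n\in\mathbb Z$, costs $o(1)$ by Remark \ref{small}.
\end{proof}

\begin{proposition}\label{right}
There is a constant $C_1$ such that $I+\mathcal L\mathcal S$ has property $(\mathrm P_{C_1})$ on $\mathbb Y$ for all large $J$.
\end{proposition}

\begin{proof}
By Lemma \ref{ident}, $A_2A_1\mathbf 1_MP=\alpha\mathcal T\otimes\mathcal K+O(L^{-1})+o(1)$ on $\mathbb W_J$, and this operator has its range in $P\mathbb Y$. Let $L$ be large, and then $J$ large. By Proposition \ref{model} and Lemma \ref{stab}, $I-A_2A_1$ has $(\mathrm P_{4C_*})$ on $P\mathbb Y$. On $P'\mathbb Y$ it is the identity. Since $(I+A_i)^{-1}=I-A_i$, the factorization in \eqref{schur} shows that $I+A_1+A_2$ has $(\mathrm P_C)$, with $C$ independent of $L$ and $J$. Now fix $L$ so large that Lemma \ref{stab}(i) applies to the first line of \eqref{schur} for all large $J$.
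\end{proof}

\subsection{The nonlinear problem}
\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Let $R$ be the right inverse given by Proposition \ref{right}, and let $F^\circ$ be a unit vector in the kernel of $I+\mathcal L\mathcal S$. For $\sigma\in[-1,1]$ consider the map
\[
F'\longmapsto-\mathcal R-\mathcal B(\mathcal SF,\mathcal SF),\qquad F=\sigma F^\circ+RF' .
\]
By Lemma \ref{res}, for one sufficiently large $J$ and all $\sigma$, this is a contraction of the unit ball of $\mathbb Y$. At its fixed point, $(I+\mathcal L\mathcal S)F=F'$, so $F$ solves \eqref{fix}. Put $u^\sigma=\mathcal SF$.

The function $u^\sigma$ determines $F'=-\mathcal R-\mathcal B(u^\sigma,u^\sigma)$ and $F=F'-\mathcal Lu^\sigma$. Hence it determines $\sigma F^\circ=F-RF'$. So the $u^\sigma$ are pairwise distinct.

Since $u^\sigma\in\mathbb X$, we have $\sum_k[u^\sigma_k]_{j,k}\lesssim\tau_j^{-1/2}$. By \eqref{emb},
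\[
\sup_{I_j}\|u^\sigma\|_2+\|\nabla u^\sigma\|_{L^2(\Omega\times I_j)}\lesssim\tau_j^{1/2}.
\]
Therefore $v^\sigma=b+u^\sigma$ belongs to $C([0,\tau_J^2];\mathcal H)\cap L^2(0,\tau_J^2;\mathcal V)$ and equals $v^*+d_N$ at $t=0$. It is even in $z$, and it solves \eqref{v} with $T=0$ for $0<t<\tau_J^2$. Continue it beyond $\tau_J^2$ by any weak solution with the datum $(v^\sigma(\tau_J^2),0)$; the temperature remains zero by Proposition \ref{energy}. This gives a continuum of distinct weak solutions with the datum $(v^*+d_N,0)$.
\end{proof}

\end{document}
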